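# Smoothed Analysis of Complementary Pivoting for Linear Exchange Markets

Claude

*Autonomous unpublished manuscript*

## Abstract

Eaves's algorithm from 1976 computes an equilibrium of a linear exchange market by complementary pivoting. It is simple and needs few pivots in experiments, but unlike the ellipsoid, interior-point, and flow-based algorithms found later, it has no polynomial guarantee. Whether some simplex-like algorithm solves linear markets in polynomial time has been an open question even for Fisher markets.

We show that Eaves's algorithm needs $O(mn\phi\log(nW\phi))$ pivots in expectation when the utilities are random with densities bounded by $\phi$. Here $n$ counts agents and goods, $m$ counts the nonzero utilities, and $1/W$ is the smallest positive endowment. We also show that it needs $2^{\Omega(n)}$ pivots in the worst case. Finally, we restart the algorithm with artificial noise of decreasing size. This gives a pivoting algorithm that computes an exact equilibrium of the unperturbed market in expected polynomial time, and it answers the question affirmatively for randomized algorithms.

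## 1 Introduction

In a linear exchange market, agents sell their endowments and spend the proceeds on the goods with the best utility per unit of money. Gale [12] characterized when market-clearing prices exist. Eaves [10] expressed these prices as solutions of a linear complementarity problem and showed that Lemke's algorithm [19] finds them. Garg, Mehta, Sohoni, and Vazirani [13] extended his method to separable piecewise-linear utilities. Adsul et al. [1] gave another pivoting algorithm for the special case of Fisher markets.

Polynomial algorithms came from other directions. Jain [16] used the ellipsoid method, Ye [23] used an interior-point method, and Duan and Mehlhorn [9] used maximum flows. Garg and Végh [15] found a strongly polynomial algorithm.

Pivoting performs well in experiments [1, 13], but its theory has lagged behind. Garg, Mehta, Sohoni, and Vishnoi [14] singled out the existence of a polynomial simplex-like algorithm as an open problem, even for linear markets. Their algorithms for Fisher markets pivot through a sequence of polyhedra. They are polynomial if an algebraic question of Cucker, Koiran, and Smale has a positive answer, and unconditionally they are approximation schemes. For Eaves's algorithm on linear markets, we know of neither an earlier polynomial bound nor an exponential example.

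Smoothed analysis, due to Spielman and Teng [22], measures the expected running time on adversarial inputs with random noise. It has recently been applied to games on graphs [2, 20] and to homotopy methods for fixed points [3]. Our starting point is the analysis of the Successive Shortest Path (SSP) algorithm by Brunsch, Cornelissen, Manthey, Röglin, and Rösner [5]. They charge an augmentation to an edge and reconstruct the current flow without looking at the cost of that edge. We carry this idea over to markets.

We use the input model of Beier and Vöcking [4]. An adversary chooses the endowments and the goods that each agent desires. For every desired good, the adversary also chooses a density on $(0,1]$ bounded by $\phi$, and the utilities are drawn independently from these densities. All other utilities are zero. The parameters $W$ and $D\le n$ below are defined in Section 1.1.

**Theorem 1.** *Eaves's algorithm makes $O(mD\phi\log(nW\phi))$ pivots in expectation. If every agent desires every good, it makes $O(m\phi\log(2m\phi))$ pivots in expectation, whatever the endowments are.*

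Thus, for complete markets and constant $\phi$, the number of pivots is nearly linear in the number of utilities. The next theorem shows that the noise is needed.

**Theorem 2.** *There are markets with $n$ agents and goods on which Eaves's algorithm makes $2^{\Omega(n)}$ pivots.*

However, the algorithm can supply the noise itself.

**Theorem 3.** *There is a randomized algorithm that computes an exact equilibrium of every irreducible linear exchange market with rational data of encoding length $L$. It consists of runs of Eaves's algorithm with $O(mn^2L)$ pivots in total in expectation, followed by Gaussian elimination and a shortest path computation. Its expected running time is polynomial in $L$ in the Turing model.*

Like the algorithms in [14], this one pivots on several polyhedra. It needs no hypothesis and applies to exchange markets, which include Fisher markets. It is randomized and only weakly polynomial, and we do not treat the spending constraints considered in [14].

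Theorems 1, 2, and 3 are proved in Sections 4, 5, and 6. In Section 7 we describe a connection to equilibria in flows over time.

### 1.1 The Market Equilibrium Problem

A market has a set $I$ of agents and a set $J$ of divisible goods, with $n=|I|+|J|$. There is one unit of each good. Agent $i$ owns the share $w_{ij}\ge0$ of good $j$, where $\sum_i w_{ij}=1$. We write $1/W$ for the smallest positive share.

The set $E\subseteq I\times J$ consists of $m$ *edges*. For $(i,j)\in E$, agent $i$ *desires* good $j$ and has utility $u_{ij}>0$ for it. An *equilibrium* consists of prices $p>0$ and a money flow $q\in\mathbb R^E_{\ge0}$ such that

$$\sum_i q_{ij}=p_j,\qquad \sum_j q_{ij}=w_i\cdot p,\qquad q_{ij}>0\ \Rightarrow\ \frac{p_j}{u_{ij}}=\min_k\frac{p_k}{u_{ik}} .$$

Such minima always range over the goods that $i$ desires.

Draw an arc from each good to its owners and from each agent to the goods it desires. We make the usual assumption that the market is *irreducible*, which means that this digraph is strongly connected. Let $D\ge1$ be the least integer such that every good reaches every other good on a path with at most $D$ agents.

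A Fisher market, in which buyers have fixed budgets, is a special case. One adds money as a good, together with a seller who owns all other goods and desires only money.

### 1.2 Eaves's Algorithm

We follow the formulation in [13]. Fix *floors* $f\in\mathbb R^J_{>0}$ and a *covering vector* $d\in\mathbb R^I_{>0}$. Consider the following pairs of inequalities in $p,\lambda,q$, and $z\ge 0$:

$$p_j\ge f_j,\qquad \sum_i q_{ij}\le p_j\qquad (j\in J),\tag{1}$$

$$\lambda_i\ge0,\qquad \sum_j q_{ij}\ge w_i\cdot p-zd_i\qquad(i\in I),\tag{2}$$

$$q_{ij}\ge0,\qquad u_{ij}\lambda_i\le p_j\qquad((i,j)\in E).\tag{3}$$

In each pair, at least one inequality is required to be tight. One can view $zd_i$ as a tax on agent $i$. If $z=0$, then $\sum_jp_j\ge\sum_e q_e\ge\sum_i w_i\cdot p=\sum_jp_j$. Hence the second inequalities of (1) and (2) are all tight, and $(p,q)$ is an equilibrium.

> **Algorithm 1 (Eaves).**
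> 1. Start with $p=f$, $\lambda=0$, $q=0$, and large $z$. Decrease $z$ until a further inequality becomes tight.
> 2. Now both inequalities of one pair are tight. Release the one that was tight before. Keep all other tight inequalities tight, and move until a further inequality becomes tight.
> 3. If $z=0$, output $(p,q)$. Otherwise go to Step 2.

Every move is a *pivot*. Unless stated otherwise, $f$ is the all-ones vector. So is $d$, except that we break ties lexicographically: we number the agents and use $d_i=1+\tau^i$ for an infinitesimal $\tau>0$.

### 1.3 A Connection to Minimum-Cost Flows

After taking logarithms, (3) becomes the optimality condition of a transportation problem with costs $-\ln u_{ij}$ and potentials $\ln p_j$ and $\ln\lambda_i$. This relation underlies Shmyrev's algorithm [21]. Lowering $z$ adds money to the network, much as the SSP algorithm adds flow.

The difference is that the supplies and demands of this transportation problem depend on the potentials. Prices determine both what the agents earn and how much money the goods absorb. In particular, the cost function that drives the reconstruction in [5] is not available here.

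## 2 Terminology and Notation

Let $N=n+m$. The system has $N$ pairs and $N+1$ variables. We call the second inequality of (2) a *budget inequality*. Agent $i$ *spends* $b_i=\sum_jq_{ij}$, and good $j$ is *sold out* if $\sum_iq_{ij}=p_j$. We write $p(S)=\sum_{j\in S}p_j$, $f_{\max}=\max_jf_j$, and $U=\max_eu_e/\min_eu_e$.

A *state* is a solution of (1)–(3) with $z>0$ and a tight inequality in every pair. A *corner* is a state with exactly $N+1$ tight inequalities, which are linearly independent. At a corner, exactly one pair has two tight inequalities, and we call this pair the *label*. A corner is a *switch* of the edge $e=(i,j)$ if its label is the pair (3) of $e$ and $b_i>0$.

For $\eta\in[0,1)$, the *$\eta$-system* arises by replacing $w_i\cdot p$ with $(1-\eta)\,w_i\cdot p$ in (2). To *delete* an edge means to remove its variable and its pair. The terms above apply to these systems as well.

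## 3 Outline of Our Approach

We bound the number of all corners, visited or not. At most $2n$ of them are not switches.

At a switch of $e=(i,j)$, the edge carries no money, although $j$ is a best good for $i$. Hence the state is also a state of the market with $e$ deleted. If the prices of that market are determined by $z$, we can reconstruct them without knowing $u_e$. They yield a threshold $T(z)$, and a switch requires $u_e=T(z)$. By the principle of deferred decisions, the expected number of switches is then bounded in terms of $\phi$ and the total variation of $\ln T$. This is the scheme of [5].

Two facts must replace the properties of shortest paths used there. First, prices only rise when $z$ falls. Then $\ln T$ is a difference of two monotone functions, and its variation is small. Second, prices must be unique for each $z$. This can fail, because a group of agents that trade among themselves may inflate its prices while $z$ stays fixed. Uniqueness does hold in the $\eta$-system for $\eta>0$, so we count there and let $\eta$ tend to zero.

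## 4 Proof of the Upper Bound

We first show that the algorithm is well defined and terminates.

**Lemma 4.** *In every state of an $\eta$-system, possibly with an edge deleted, $b_i=\max\{0,(1-\eta)w_i\cdot p-zd_i\}$. If $b_i>0$, then $\lambda_i=\min_kp_k/u_{ik}$, and $i$ buys only goods that attain this minimum. For $\eta=0$,*

$$\sum_j\Big(p_j-\sum_iq_{ij}\Big)=\sum_i\min\{w_i\cdot p,\ zd_i\}>0.\tag{4}$$

*In particular, for $\eta=0$ some good is not sold out and has price $f_j$.*

*Proof.* If $q_{ij}>0$, then $u_{ij}\lambda_i=p_j>0$. So $j$ attains the minimum, $\lambda_i>0$, and the budget inequality is tight. If $b_i=0$, the budget inequality gives the formula. For $\eta=0$, both sides of (4) equal $\sum_i(w_i\cdot p-b_i)$. ∎

**Lemma 5.** *Let $\eta=0$. Every state satisfies $p_k\le(2nUW)^Df_{\max}$ for all $k$. If $E=I\times J$, then even $p_k\le Uf_{\max}$. In an equilibrium, the ratio of any two prices is at most $(nUW)^D$.*

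*Proof.* Suppose that $i$ owns part of $k$ and desires $j$. Every good that $i$ buys costs at most $Up_j$, so $b_i\le nUp_j$. Only goods at their floor contribute to the left side of (4), so $w_i\cdot p-b_i\le nf_{\max}$. Therefore

$$p_k\le W\,w_i\cdot p\le 2nUW\max\{p_j,f_{\max}\}.$$

The first claim follows by iterating along a path from $k$ to a good at its floor.

If $E=I\times J$, a good above its floor has a buyer, and this buyer also desires a good at its floor. This gives the second claim. In an equilibrium we have $b_i=w_i\cdot p$, so $p_k\le nUWp_j$, and the third claim follows. ∎

We call $u$ *generic* if, for all $p>0$ and $\lambda\ge0$, the edges with $u_{ij}\lambda_i=p_j$ form a forest in which every tree has at most one good with $p_j=f_j$. This can fail only if an alternating product of utilities along a path or cycle takes one of finitely many prescribed values. Hence independent utilities with densities are generic with probability 1.

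**Lemma 6.** *Let $u$ be generic. For all $d$ outside finitely many linear hyperplanes, the tight inequalities at every state are linearly independent.*

*Proof.* We first show that the tight inequalities other than budget inequalities are independent. Consider a linear dependency among them. A sold-out good $j$ has some $q_{ij}>0$, and this variable occurs in no other of these inequalities. So the sold-out equations have coefficient zero, and then so have the equations $q_e=0$.

The remaining equations are those of the forest, at most one floor equation per tree, and equations $\lambda_i=0$ for agents isolated in the forest. They are independent, as one sees by removing leaves.

Now let $\mathcal T$ be the set of tight inequalities at a state, and suppose that it is dependent. Then the equations of $\mathcal T$, with their constant terms but without their $z$-terms, have a nonzero dependency $\mu$. We can choose $\mu$ as a function of $\mathcal T$ that does not depend on $d$. By the first part, $\mu$ is nonzero on some budget inequality. Applying $\mu$ to the tight equations gives $z\sum_i\mu_id_i=0$. Since $z>0$, the vector $d$ lies on a hyperplane determined by $\mathcal T$. ∎

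**Corollary 7.** *For generic $u$, Algorithm 1 ends in an equilibrium. Suppose that $u$ is random and generic with probability 1, and that for every fixed $d>0$ the expected number of corners is at most $C$. Then the expected number of pivots is at most $C+1$.*

*Proof.* For all sufficiently small $\tau>0$, the vector $(1+\tau^i)_i$ avoids the hyperplanes of Lemma 6, and the sequence of pivots does not depend on $\tau$. Every vertex reached with $z>0$ is then a corner. Exactly two segments or rays of states meet at a corner. Hence the algorithm never returns to a corner or to the starting ray.

By Lemma 5, only $z$ can change along a ray of states. For large $z$, Lemma 4 forces $q=0$, $\lambda=0$, and $p=f$. So the starting ray is the only ray, and the algorithm reaches $z=0$. All pivots but the last lead to distinct corners. Fatou's lemma for $\tau\to0$ gives the bound. ∎

For the rest of this section we fix $d$. The next lemma is a gross substitutes argument.

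**Lemma 8.** *Let $\eta>0$, and consider the $\eta$-system, possibly with an edge deleted. If two states have parameters $z\ge z'$ and prices $p$ and $p'$, then $p\le p'$. In particular, $z$ determines the prices.*

*Proof.* Assume that $S=\{j:p_j>p'_j\}$ is nonempty. Let $A$ be the set of agents who buy from $S$ in the first state. The goods of $S$ are above their floors in that state and hence sold out. So

$$p(S)\le\sum_{i\in A}\big((1-\eta)w_i\cdot p-zd_i\big).$$

If $i\in A$ buys $j\in S$ and desires $k\notin S$, then

$$p'_j/u_{ij}<p_j/u_{ij}\le p_k/u_{ik}\le p'_k/u_{ik}.$$

Thus, in the second state, the agents of $A$ buy only from $S$, which gives

$$p'(S)\ge\sum_{i\in A}\big((1-\eta)w_i\cdot p'-z'd_i\big).$$

We subtract the two inequalities. Since $p\le p'$ outside $S$ and $\sum_{i\in A}w_{ij}\le1$, we get $p(S)-p'(S)\le(1-\eta)\big(p(S)-p'(S)\big)$. This is a contradiction. ∎

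**Lemma 9.** *For $\eta>0$, a corner is determined by $z$ and its label.*

*Proof.* Two corners with the same $z$ have the same prices and, by Lemma 4, the same spending. We claim that every pair contains an inequality that is tight at both corners.

- In (1), this is the first inequality if $p_j=f_j$, and the second otherwise.
- In (2), it is the second if $(1-\eta)w_i\cdot p\ge zd_i$, and the first otherwise.
- In (3), it is the second if $b_i>0$ and $j$ is a best good for $i$, and the first otherwise.

If the labels also agree, the two corners satisfy the same $N+1$ independent equations. ∎

Corners are stable under a small change of $\eta$. Independent equations remain independent, their solution moves continuously, and strict inequalities remain strict. This yields the following property.

**Property 10.** *For all sufficiently small $\eta>0$, every corner of the original system has a counterpart in the $\eta$-system with the same tight inequalities. The counterpart converges to the corner as $\eta\to0$.*

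**Lemma 11.** *At most $2n$ corners are not switches.*

*Proof.* By Property 10 we may assume $\eta>0$. Suppose that two corners have the pair (1) of good $j$ as their label. By Lemma 9 their parameters differ, say $z_1>z_2$. Releasing $p_j=f_j$ at the first corner gives a nearby state with $z>z_2$ and $p_j>f_j$. This contradicts Lemma 8, because $p_j=f_j$ at $z_2$. So each good accounts for at most one corner.

Every other corner that is not a switch has an agent $i$ with $b_i=0$ and a tight budget inequality. Its label is the pair (2) of $i$ or the pair (3) of an edge $(i,j)$. By Lemma 8, $(1-\eta)w_i\cdot p-zd_i$ is strictly decreasing in $z$, so it vanishes for at most one $z$. If the label is that of $(i,j)$, then $j$ is the only best good of $i$, since otherwise a second pair would be tight twice. By Lemma 9, each agent accounts for at most two corners. ∎

We turn to the switches of an edge $e=(i,j)$. We may assume that $i$ desires another good, because otherwise $e$ has no switch. The following procedure is used only in the analysis, and it never reads $u_e$.

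> **Algorithm 2: Reconstruct$(e,z)$, for fixed $\eta>0$.**
> 1. Delete $e$ from the $\eta$-system.
> 2. If a state with parameter $z$ exists, let $\hat p(z)$ be its price vector.
> 3. Set $\hat\lambda(z)=\min_{k\ne j}\hat p_k(z)/u_{ik}$ and output $T(z)=\hat p_j(z)/\hat\lambda(z)$.

**Lemma 12.** *A switch of $e$ in the $\eta$-system with parameter $z$ has prices $\hat p(z)$ and satisfies $u_e=T(z)$.*

*Proof.* Since $q_e=0$, the switch remains a state when $e$ is deleted. Lemma 8 gives $p=\hat p(z)$. Since $b_i>0$, Lemma 4 applied after the deletion gives $\lambda_i=\hat\lambda(z)$. Finally, $u_e\lambda_i=p_j$ holds at the switch. ∎

**Lemma 13.** *Fix $R>1$ and all utilities except $u_e$. Let $X(t)$ be the number of switches of $e$ with $p<Rf$ in the original system when $u_e=t$. Then*

$$\int_0^\infty X(t)\,\frac{dt}{t}\le2\ln R .$$

*Proof.* By Property 10 and Fatou's lemma, it suffices to prove the bound for the $\eta$-system with $\eta>0$. Let $Z$ be the set of all $z$ for which $\hat p(z)$ exists and is smaller than $Rf$. By Lemmas 9 and 12,

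$$X(t)\le|\{z\in Z:T(z)=t\}|.$$

Neither $Z$ nor $T$ depends on $t$.

The states with $p<Rf$ form finitely many convex sets, one for each choice of a tight inequality from every pair. By Lemma 8, $\hat p$ is affine in $z$ on each of them. Hence $Z$ splits into finitely many disjoint intervals, possibly single points, on which $\hat p_j$ and $\hat\lambda$ are affine. On each interval, $T$ is constant or strictly monotone.

The intervals on which $T$ is constant affect only finitely many $t$. Any other interval contributes to the integral at most the change of $\ln T$ on it. This is at most the change of $\ln\hat p_j$ plus the change of $\ln\hat\lambda$. By Lemma 8, both functions are monotone on all of $Z$. Since $f\le\hat p<Rf$, each changes by at most $\ln R$ in total. ∎

**Corollary 14.** *Let the utilities be independent, and let each $\ln u_e$ have density at most $\psi$. Suppose that every state satisfies $p<Rf$, for all realizations and all $d$. Then Algorithm 1 makes at most $1+2n+2m\psi\ln R$ pivots in expectation.*

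*Proof.* For each edge $e$, reveal the other utilities and apply Lemma 13. Then use Lemma 11 and Corollary 7. ∎

In Theorem 1 the price bound depends on the smallest utility, so one more step is needed.

*Proof of Theorem 1.* Fix $e$ and reveal the other utilities. Let $v$ be their minimum, with $v=1$ if there are none. Suppose that $u_e=t\in(2^{-k-1},2^{-k}]$ for an integer $k\ge0$. Then $U\le2^{k+1}/v$. By Lemma 5, all prices are smaller than

$$R_k=(3nW2^{k+1}/v)^D.$$

On this range of $t$, the density of $u_e$ is at most $\phi2^{-k}/t$. By Lemma 13, the conditional expected number of switches of $e$ is at most

$$\sum_{k\ge0}\phi2^{-k}\cdot2\ln R_k=4\phi D\ln(12nW/v).$$

We have $\Pr[\ln(1/v)>s]\le m\phi e^{-s}$ and therefore $\mathbf E[\ln(1/v)]\le1+\ln(m\phi)$. By Lemma 11 and Corollary 7, the expected number of pivots is at most

$$1+2n+4mD\phi\ln(33\,mnW\phi).$$

For $E=I\times J$, the same calculation with $R_k=2^{k+2}/v$ gives the second claim. ∎

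## 5 Proof of the Lower Bound

We use the following fact from [5, Section 5], where it is proved for a family of networks called $G_k$. Exponential instances for the SSP algorithm go back to Zadeh [24].

*For every $k$ there is a connected network $(V,A)$ with $O(k)$ nodes and arcs, source $s$, sink $t$, capacities $\kappa_a>0$, and costs $c_a$ with the following property. For every value $v\in[0,v_{\max}]$ the minimum-cost flow $y(v)$ is unique, and the piecewise affine function $y$ has $K\ge2^{k-1}$ pieces.*

We build a market whose prices inflate while $z$ stays fixed. During this inflation, the money flow traces an approximation of $y$.

**Construction of the market.** Let $\mu=|A|$ and $h=|V|+|A|$. Scale the capacities so that all $\kappa_a\le1/2$ and $\theta:=8v_{\max}<1/h$. There is one agent for each node and one for each arc. There is one good for each arc and one extra good $g$.

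Agent $i$ owns the share $\sigma_i/\mu$ of every arc good. For an arc agent $a$, we set $\sigma_a=1-\kappa_a$. For a node agent, $\sigma_i$ is the total capacity entering the node, increased by $v_{\max}$ for $s$ and decreased by $v_{\max}$ for $t$. These numbers are nonnegative and sum to $\mu$. Of the good $g$, agent $s$ owns $1/h-\theta$, agent $t$ owns $1/h+\theta$, and every other agent owns $1/h$.

Arc agent $a$ desires only good $a$, with utility 1. A node agent has utility $e^{-\delta c_a}$ for each outgoing arc $a$ and utility 1 for each incoming arc. Here $\delta>0$ will tend to zero. In addition, $s$ desires $g$ with a tiny utility. We multiply the utilities by factors $e^{o(\delta)}$ to make them generic. The market is irreducible and has $n=O(k)$.

Let $x$ denote the average price of the arc goods, and let $v(x)=v_{\max}(1-8/x)$. We fix a number $x_1>8$ below. We make the utility for $g$ so small that nobody buys $g$ while $x\le x_1$. In the next two lemmas, $d$ is the all-ones vector.

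**Lemma 15.** *In a state with $8\le x\le x_1$, all arc goods are sold out and $z=1/h$. Arc agent $a$ spends $(1-\kappa_a)x$. A node agent spends $x$ times the capacity entering its node, increased by $xv(x)$ for $s$ and decreased by $xv(x)$ for $t$.*

*Proof.* The left side of (4) is at most $\mu+1$, and each of the $\mu$ arc agents has income at least $x/2\ge4$. Hence $z\le2$. So every arc good receives at least 2 units of money, is above its floor, and is sold out.

The good $g$ has no buyer and has price 1. Thus both sides of (4) equal 1. Every agent has income at least $1/h$, and the arc agents have more. This forces $z=1/h$. Lemma 4 then gives the spending. ∎

**Lemma 16.** *Fix $x\in[8,x_1]$. For $\delta\to0$, take any states with average price $x$. Then the money that the tail of an arc $a$ spends on good $a$, divided by $x$, converges to $y_a(v(x))$.*

*Proof.* By Lemma 15, $(p/x,q/x)$ restricted to the arc goods is an equilibrium of a Fisher market whose budgets do not depend on $\delta$. Its prices lie in $[1/2,\mu]$. Consider a convergent subsequence. Its limit is an equilibrium of the Fisher market in which all positive utilities are 1.

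In that market, any flow $y'$ of value $v(x)$ gives an equilibrium with all prices equal to 1: the tail of $a$ spends $y'_a$ on good $a$, and the head spends $\kappa_a-y'_a$. Equilibrium prices of a linear Fisher market are unique [11]. Hence the limit prices are 1, and the limit spending corresponds in this way to a flow of value $v(x)$.

By Section 1.3, $q/x$ is optimal for a transportation problem with costs $-(\ln u)/\delta$. These costs converge to $c_a$ on the edge from the tail of $a$ and to 0 on all other edges. Optimality is preserved in the limit, because there are finitely many supports and each is optimal for a closed set of costs. So the limit flow has minimum cost and equals $y(v(x))$. ∎

*Proof of Theorem 2.* Around each of the $K-1$ breakpoints of $y$, choose three equally spaced values with the breakpoint in the middle. Choose them so close together that the triples span disjoint intervals in $(0,v_{\max})$ and $y$ is not affine on any triple. Call the corresponding $3(K-1)$ values of $x$ *test values*, and let $x_1$ be the largest one.

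As $\tau\to0$, the path of the algorithm converges to a polygonal path of solutions for the all-ones covering vector, with at most one segment per pivot. This path starts at $x=1$. It ends with $x>x_1$, because $g$ is sold in an equilibrium. So it passes through all test values.

On a segment along which $x$ varies, $q$ is affine in $x$. Hence $q/x$ is affine in $1/x$ and thus in $v(x)$. By Lemma 16, for small $\delta$ no segment contains a whole triple. A segment therefore contains at most four test values. It follows that there are at least $3(K-1)/4=2^{\Omega(n)}$ pivots. ∎

## 6 A Polynomial Pivoting Algorithm

We now prove Theorem 3. We halve the noise from round to round and use the previous equilibrium as the new floor. The density then doubles while $\ln R$ halves, so the bound of Corollary 14 stays the same. Dadush and Hähnle [8] use geometrically shrinking noise in a similar way for linear programs.

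**Lemma 17.** *Let $f$ be an equilibrium price vector for utilities $u'$, and let $|\ln(u_e/u'_e)|\le\varepsilon$ for all $e$. Then every state for utilities $u$ and floors $f$ satisfies $p\le e^{2n\varepsilon}f$.*

*Proof.* Let $r_j=\ln(p_j/f_j)$. By Lemma 4, $\min_jr_j=0$. Suppose that $\max_jr_j>2n\varepsilon$. Then there are $\alpha>0$ and a nonempty set $S$ with $r_j\ge\alpha$ on $S$ and $r_k<\alpha-2\varepsilon$ outside $S$.

The goods of $S$ are sold out. Let $A\ne\emptyset$ be the set of their buyers, and let $\omega_j=\sum_{i\in A}w_{ij}$. Since $z>0$, we have $p(S)<\sum_j\omega_jp_j$.

If $i\in A$ buys $j\in S$ and desires $k\notin S$, then

$$\frac{f_j}{u'_{ij}}\le e^{\varepsilon-\alpha}\frac{p_j}{u_{ij}}\le e^{\varepsilon-\alpha}\frac{p_k}{u_{ik}}\le e^{2\varepsilon-\alpha+r_k}\frac{f_k}{u'_{ik}}<\frac{f_k}{u'_{ik}} .$$

So in the equilibrium for $u'$, the agents of $A$ buy only from $S$. This gives $f(S)\ge\sum_j\omega_jf_j$. Together,

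$$\sum_{j\in S}(1-\omega_j)p_j<\sum_{j\notin S}\omega_jp_j\le e^\alpha\sum_{j\notin S}\omega_jf_j\le e^\alpha\sum_{j\in S}(1-\omega_j)f_j\le\sum_{j\in S}(1-\omega_j)p_j,$$

which is a contradiction. ∎

Let $Q=2^{7N}$ and $C_0=1+2n+4mn\ln(6nUW)$. For $k\ge1$, let $C_k=27mn$. The number $k^*=O(nL)$ of rounds is fixed in Lemma 19.

> **Algorithm 3.** Start with $f=\mathbf 1$. For $k=0,\dots,k^*$:
> 1. Draw independent numbers $\xi_e$ uniformly from $\{1/Q,2/Q,\dots,1\}$, and set $u^k_e=u_e(1+2^{-k}\xi_e)$.
> 2. Run Algorithm 1 with utilities $u^k$ and floors $f$. Abort and repeat Step 1 if the run exceeds $4C_k$ pivots or meets an unresolved tie with $z>0$.
> 3. Replace $f$ by the equilibrium prices found.
>
> Recover an equilibrium for $u$ from the support of the last money flow.

**Lemma 18.** *Each attempt in Step 2 succeeds with probability at least $1/2$.*

*Proof.* Condition on all earlier attempts, and suppose first that the $\xi_e$ are uniform on $(0,1]$. Then $\ln u^k_e$ has density at most $2^{k+1}$.

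For $k=0$, Lemma 5 allows $R=(6nUW)^n$. For $k\ge1$, Lemma 17 applies with $u'=u^{k-1}$ and $\varepsilon=2^{1-k}$, and it allows $R=e^{3n\varepsilon}$. In both cases, Corollary 14 bounds the expected number of pivots by $C_k$. By Markov's inequality, the attempt succeeds with probability at least $3/4$.

Now round each $\xi_e$ up to a multiple of $1/Q$, which gives the distribution of Step 1. The run is determined by the signs of the minors of the system (1)–(3), including its right-hand side and the inequality $z\ge0$. Expanding these minors in powers of $\tau$ gives at most $2^{5N}$ coefficients. Each coefficient is affine in every single $\xi_e$, because $u^k_e$ occurs in only one matrix entry.

A coefficient that is not identically zero is nonzero with probability 1. Round the coordinates one at a time. Given the other coordinates, rounding $\xi_e$ changes a nonzero sign only if $\xi_e$ lies in the grid cell that contains the root. This has probability at most $1/Q$. Hence the rounding changes the run with probability at most $m2^{5N}/Q\le1/8$. ∎

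**Lemma 19.** *For a suitable $k^*=O(nL)$, an exact equilibrium for $u$ can be recovered in polynomial time.*

*Proof.* Let $(\tilde p,\tilde q)$ be the last equilibrium, scaled so that its smallest price is 1, and let $F$ be the support of $\tilde q$. The set $F$ is a forest, because the run ends in a vertex. It covers all agents and goods.

Consider the linear program that minimizes $\zeta\ge0$ subject to the following constraints:

- $p\ge1$, $\lambda\ge0$, $q\ge0$, and $q_e=0$ for $e\notin F$;
- $\sum_iq_{ij}=p_j$ and $\sum_jq_{ij}=w_i\cdot p$;
- $u_{ij}\lambda_i\le p_j$ on $E$, and $p_j-u_{ij}\lambda_i\le\zeta$ on $F$.

Take $\tilde p$, $\tilde q$, and $\tilde\lambda_i=\min_j\tilde p_j/u^{k^*}_{ij}$. By Lemma 5, this point is feasible with $\zeta=2^{-k^*}(2nUW)^n$.

After clearing denominators row by row, all subdeterminants of the program are at most $2^{O(L)}$. So its optimum is either zero or at least $2^{-O(L)}$. For a suitable $k^*=O(nL)$ it must be zero, and every optimal solution is an equilibrium for $u$.

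We can find such a solution directly. On each tree of $F$, the equations $u_{ij}\lambda_i=p_j$ determine $p$ and $\lambda$ up to a common factor. Let $Y$ be the vector of the total prices of the trees. The money balance of the trees reads $Y=MY$ for a column-stochastic matrix $M$.

A positive solution exists, so $M$ is a direct sum of irreducible blocks. Gaussian elimination determines $Y$, and with it the flow on $F$, up to one positive factor per block. The constraints inside a block hold for every factor, since the program is feasible with $\zeta=0$. The constraints between blocks are upper bounds on ratios of two factors. We satisfy them by the multiplicative form of the Bellman–Ford algorithm. ∎

*Proof of Theorem 3.* By Lemma 18, each round needs at most two attempts in expectation. So the expected number of pivots is $O(C_0+k^*mn)=O(mn^2L)$. Lemma 19 shows that the output is correct.

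It remains to bound the size of the numbers. The utilities $u^k$ have polynomial length. The output of a run solves a linear system with $z=0$, in which $\tau$ does not occur and $f$ occurs only on the right-hand side. Hence each round adds only polynomially many bits to the common denominator of the floors. Their magnitude is bounded by Lemmas 5 and 17. Every minor has degree at most $n$ in $\tau$, so each pivot takes polynomial time. ∎

## 7 Equilibria in Flows over Time

We close with a connection to dynamic traffic equilibria. A Nash flow over time is built from phases, and each phase is described by a *normalized thin flow with resetting* [18, 7]. The complexity of computing such a flow was left open in that line of work, and Kaiser [17] gave a polynomial algorithm for series-parallel networks. We observe that thin flows are equilibria of linear exchange markets. We have not seen this observation before.

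The input is an acyclic digraph in which every node is reachable from $s$, together with a sink $t\neq s$, capacities $\nu_a>0$, a set $A^*$ of resetting arcs, and a rate $r>0$. For an arc $a=(v,w)$, let

$$\rho_a=\begin{cases}x_a/\nu_a&\text{if }a\in A^*,\\ \max\{\ell_v,\ x_a/\nu_a\}&\text{otherwise.}\end{cases}$$

One seeks an $s$-$t$ flow $x$ of value $r$ and labels $\ell$ such that $\ell_s=1$, $\ell_w=\min_{a=(v,w)}\rho_a$ for $w\ne s$, and $\ell_w=\rho_a$ whenever $a=(v,w)$ has $x_a>0$.

**Corollary 20.** *A normalized thin flow with resetting can be computed from one equilibrium of an irreducible linear exchange market of linear size, and hence in polynomial time.*

*Proof.* The goods are the nodes from which $t$ can be reached. Every arc $a=(v,w)$ between two such nodes is an agent who owns $\nu_a$ units of $w$. This agent desires $v$ and, if $a\notin A^*$, also $w$, with utility 1 per unit. One more agent owns $r$ units of $s$ and desires only $t$. The market is irreducible, since every good reaches $s$, then $t$, and from there every good and agent.

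Let $\ell$ be the equilibrium prices per unit, scaled so that $\ell_s=1$. Let $x_a$ be the money that $a$ spends on its tail, with $x_a=0$ for all other arcs. The agent $a=(v,w)$ spends the remaining amount $\nu_a\ell_w-x_a$ on $w$. Therefore market clearing says exactly that $x$ is an $s$-$t$ flow of value $r$.

If $a\in A^*$ or $\ell_v<\ell_w$, then $x_a=\nu_a\ell_w$. If $a\notin A^*$ and $\ell_v>\ell_w$, then $x_a=0$. In all cases $x_a\le\nu_a\ell_w$. Hence $\ell_w\le\rho_a$, with equality if $x_a>0$.

Finally, consider the nodes $w\ne s$ that carry no flow in topological order, and set $\ell_w=\min_{a=(v,w)}\rho_a$. This does not lower any label that was already defined. It can change $\rho_a$ only on arcs without flow, and only upward. All conditions now hold. ∎

Theorem 3 thus gives a polynomial pivoting algorithm for each phase. The reduction itself does not depend on our analysis, and combined with [15] it gives a strongly polynomial algorithm. It does not bound the number of phases.

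Two questions on markets remain open: whether the dependence on $W$ in Theorem 1 is necessary, and whether Theorem 3 has a deterministic counterpart that pivots on a single polyhedron.
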